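\documentclass{amsart}
\usepackage{amsmath,amssymb}

\newcommand{\ol}{\overline}
\newcommand{\R}{\mathbb{R}}
\newcommand{\tr}{\operatorname{tr}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\numberwithin{equation}{section}

\begin{document}

\title[Degenerate Hessian equations]
{Optimal $C^{1,\alpha}$ estimates for degenerate $k$-Hessian equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Second order estimates for degenerate $k$-Hessian equations rest on the regularity of a root of the right hand side $f$, which even a polynomial need not have. We develop a regularity theory with no assumption of this kind. For $2\le k\le n$ and $0<\gamma<1$, we prove that the solution of the Dirichlet problem in a uniformly $(k-1)$-convex domain, with general boundary values, is $C^{1,\gamma/k}$ up to the boundary whenever $f\ge0$ and $f\in C^{k-2,\gamma}$. The exponent $\gamma/k$ is optimal, and if $f$ has fewer than $k-2$ derivatives the solution need not be differentiable.
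\end{abstract}

\maketitle

\section{Introduction}

Let $\Omega\subset\R^n$ be a bounded domain and let $2\le k\le n$. We study the Dirichlet problem
\begin{equation}\label{DP}
\left\{\begin{aligned}
\sigma_k(D^2u)&=f &&\text{in }\Omega,\\
u&=\varphi &&\text{on }\partial\Omega,
\end{aligned}\right.
\end{equation}
where $f\ge0$ and $\sigma_k(M)$ is the $k$-th elementary symmetric function of the eigenvalues of a symmetric matrix $M$. The case $k=n$ is the Monge--Amp\`ere equation. We write
\[
\Gamma_k=\{M:\ \sigma_j(M)>0\text{ for }1\le j\le k\}.
\]
A $C^2$ function is $k$-convex if its Hessian lies in $\ol\Gamma_k$. The domain is uniformly $(k-1)$-convex if the second fundamental form of $\partial\Omega$ lies in $\Gamma_{k-1}$ at every point. Solutions $u\in C(\ol\Omega)$ are understood in the viscosity sense. That is, if a $C^2$ function $\phi$ touches $u$ from above at $x$, then $D^2\phi(x)\in\ol\Gamma_k$ and $\sigma_k(D^2\phi(x))\ge f(x)$. If it touches from below and $D^2\phi(x)\in\Gamma_k$, then $\sigma_k(D^2\phi(x))\le f(x)$.

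For smooth data with $f>0$, the solution is smooth by the theorem of Caffarelli--Nirenberg--Spruck \cite{CNS}. When $f$ may vanish, the theory has been built on hypotheses about a root of $f$. Krylov \cite{K1,K2} obtained $u\in C^{1,1}(\ol\Omega)$ when $f^{1/k}\in C^{1,1}$, and Ivochkina--Trudinger--Wang \cite{ITW} gave another proof. The condition
\begin{equation}\label{root}
f^{1/(k-1)}\in C^{1,1}(\ol\Omega)
\end{equation}
was used for $k=n$ by Guan \cite{Guan} and Guan--Trudinger--Wang \cite{GTW}. For $k<n$, Dong \cite{Dong} treated zero boundary values, Jiao--Wang \cite{JW} treated convex solutions with general boundary values, and Lyu \cite{Lyu2} recently settled the case $k=2$. Conditions on other roots of $f$ are considered in \cite{Lyu1}. The exponent in \eqref{root} cannot be improved, by examples of Wang \cite{Wang95} and Dinew--Pli\'s--Zhang \cite{DPZ}.

For $k\ge3$, condition \eqref{root} fails for a function as simple as $f=x_1^2$. As pointed out in \cite{GTW} (see also \cite{Lyu1}), one would like to assume nothing about $f\ge0$ except smoothness. This leads to a basic question: how regular is $u$ if all we know is that $f$ is nonnegative and belongs to a given H\"older class?

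Little seems to be known about this question. Guan \cite{Guan} proved $C^{1,1}$ regularity for $k=n=3$, $\varphi=0$ and $0\le f\in C^{3,1}(\R^3)$. The $C^{1,\alpha}$ theory of Caffarelli \cite{Caf} for the Monge--Amp\`ere equation and its global version \cite{CTW} require the measure $f\,dx$ to be doubling. This holds for polynomials, but not for general smooth functions. The recent papers \cite{He,LMZ} give interior gradient bounds for rough right hand sides. To our knowledge, it was not known whether the solution is differentiable for every smooth $f\ge0$, even for the Monge--Amp\`ere equation in a ball of dimension $n\ge4$.

Our main result determines how many derivatives of $f$ are needed for $C^{1,\alpha}$ regularity, together with the optimal exponent above this threshold.

\begin{theorem}\label{main}
Let $2\le k\le n$ and $0<\gamma<1$. Suppose that $\Omega$ is uniformly $(k-1)$-convex, $\partial\Omega\in C^{3,1}$, $\varphi\in C^{3,1}(\partial\Omega)$, $f\in C^{k-2,\gamma}(\ol\Omega)$ and $f>0$ on $\ol\Omega$. Then every $k$-convex solution $u\in C^2(\ol\Omega)$ of \eqref{DP} satisfies
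\begin{equation}\label{est}
|u|_{C^{1,\gamma/k}(\ol\Omega)}\le C\Big(|\varphi|_{C^{3,1}(\partial\Omega)}+|f|_{C^{k-2,\gamma}(\ol\Omega)}^{1/k}\Big),
\end{equation}
where $C$ depends only on $n$, $k$, $\gamma$ and $\Omega$.
\end{theorem}

Neither $u$ nor $\Omega$ is assumed to be convex, and no lower bound for $f$ enters \eqref{est}. Approximation therefore gives the following theorem.

\begin{theorem}\label{exist}
Let $k,\gamma,\Omega,\varphi$ be as in Theorem \ref{main}, and let $f\in C^{k-2,\gamma}(\ol\Omega)$ be nonnegative. Then \eqref{DP} has a unique solution. It belongs to $C^{1,\gamma/k}(\ol\Omega)$ and satisfies \eqref{est}. In particular, for every smooth $f\ge0$ the solution belongs to $C^{1,\alpha}(\ol\Omega)$ for all $\alpha<1/k$.
\end{theorem}

Both the number $k-2$ and the exponent $\gamma/k$ are optimal, even for convex solutions in a ball.

\begin{theorem}\label{sharp}
Let $2\le k\le n$, $0<\gamma<1$ and $\Omega=B_1$.
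\begin{enumerate}
\item For every $\alpha'>\gamma/k$ there are $\varphi\in C^\infty(\partial\Omega)$ and $0\le f\in C^{k-2,\gamma}(\ol\Omega)$ such that the solution of \eqref{DP} is convex and is not in $C^{1,\alpha'}_{\rm loc}(\Omega)$.
\item If $k\ge3$, there are $\varphi\in C^\infty(\partial\Omega)$ and $0\le f\in C^{k-3,\gamma}(\ol\Omega)$ such that the solution is convex and is not differentiable at the origin.
\end{enumerate}
\end{theorem}

These examples use the anisotropic scaling of \cite{Wang95,DPZ}, and the point of Theorem \ref{main} is that nothing worse can happen. We make no claim about the best exponent when $f$ has $k-1$ or more derivatives, and we do not address the $C^{1,1}$ estimate under \eqref{root}.

The first difficulty in proving Theorem \ref{main} is that $f^{1/k}$ is only H\"older continuous, so the concave equation $\sigma_k^{1/k}(D^2u)=f^{1/k}$ cannot be differentiated. We show that such a root nevertheless obeys a \emph{one-sided} bound of order greater than one. If $P$ is a polynomial of degree at most $k$, then $|P|^{1/k}$ is subharmonic for the fractional Laplacian of order $1+1/k$ (Lemma \ref{contour}). For two-sided results on roots of smooth functions, see \cite{GG}. We then compare $u$ with an average of its translates, weighted by the stable law of this order. Comparison with averages is familiar from H\"older estimates for the complex Monge--Amp\`ere equation \cite{GKZ}, but here the choice of the weight is essential. By itself this argument would require $k+\gamma$ derivatives of $f$. We save two of them by observing that the average has a large Laplacian at the point of comparison. At such a point the Newton--Maclaurin inequality gives a gain, as in \cite{Guan,Dong,JW}.

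The second difficulty is that the average is nonlocal, so that $u$ has to be continued across $\partial\Omega$ as a subsolution without creating a corner. This requires a $C^{2\gamma/k}$ estimate for the normal derivative along $\partial\Omega$. We obtain it by combining the rigid motions used in \cite{CNS} with a two-point maximum principle in the spirit of Ishii--Lions \cite{IL}.

Section 2 collects preliminary facts. The inequality for roots is proved in Section 3, and Section 4 uses it to reduce Theorem \ref{main} to the construction of an extension. Sections 5 and 6 contain the boundary estimates and finish the proofs of Theorems \ref{main} and \ref{exist}. The examples are given in Section 7.

\section{Preliminaries}

In Sections 2--6 we put
\[
\alpha=\frac\gamma k,\qquad \beta=1+\alpha,\qquad s=k-2+\gamma,\qquad q=1+\frac1k .
\]
Thus $2\alpha<1$, $\beta<q$ and $k\beta-2=s$. Unless stated otherwise, $c$ and $C$ are positive constants depending only on $n,k,\gamma,\Omega$.

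We recall some standard properties of $\sigma_k$; see \cite{CNS,Wang09}. The cone $\Gamma_k$ is convex and contains the positive definite matrices. The function $F=\sigma_k^{1/k}$ is concave and homogeneous, hence superadditive, on $\ol\Gamma_k$. If $M\in\Gamma_k$, then $|M|\le\tr M$, and the restriction $M|_{e^\perp}$ lies in $\Gamma_{k-1}$ for every unit vector $e$. For every symmetric $M$,
\begin{equation}\label{rank1}
\sigma_j(M+\Lambda\, e\otimes e)=\sigma_j(M)+\Lambda\,\sigma_{j-1}(M|_{e^\perp}).
\end{equation}
For $M\in\ol\Gamma_k$ and $\epsilon>0$ we have
\begin{align}
\sigma_k(M+\epsilon I)&\ge\sigma_k(M)+c\,\epsilon^{k-1}\tr(M+\epsilon I),\label{gain1}\\
\sigma_k(M+\epsilon I)^{\frac1{k-1}}&\ge\sigma_k(M)^{\frac1{k-1}}+c\,\epsilon\,(\tr M)^{\frac1{k-1}}.\label{gain2}
\end{align}
The first inequality follows by expanding in powers of $\epsilon$. The second follows by integrating the Newton--Maclaurin inequality
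\[
\frac{d}{d\epsilon}\sigma_k=(n-k+1)\sigma_{k-1}\ge c\,\sigma_k^{1-\frac1{k-1}}\sigma_1^{\frac1{k-1}},
\]
in which all terms are evaluated at $M+\epsilon I$.

Let $\mathcal A=\{DF(M):M\in\Gamma_k\}$. Its elements are positive definite, and it contains a multiple of $I$. For $b\ge0$,
\begin{equation}\label{linear}
M\in\ol\Gamma_k\text{ and }F(M)\ge b
\quad\Longleftrightarrow\quad
\tr(LM)\ge b\ \text{ for all }L\in\mathcal A.
\end{equation}
The forward implication is concavity. Conversely, if $t>0$ and $M+tI\in\Gamma_k$, the choice $L=DF(M+tI)$ gives $F(M+tI)\ge b+tF(I)$. Since $F=0$ on $\partial\Gamma_k$, we can decrease $t$ to $0$.

Let $d$ be the signed distance to $\partial\Omega$, positive in $\Omega$, and let $\nu$ be the interior unit normal. As in \cite{CNS}, there are $\psi\in C^{3,1}(\R^n)$ and positive constants $K,\theta,t_0$ such that $\psi<0$ in $\Omega$ and
\begin{equation}\label{psi}
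\psi=-d+Kd^2\ \text{ on }\{|d|\le t_0\},\qquad
D^2\psi-2\theta I\in\Gamma_k\ \text{ on }\{d\ge-t_0\}.
\end{equation}
One may take a regularized maximum of $-d+Kd^2$ and a suitable small convex quadratic polynomial. We take $t_0<\min\{1,1/(4K)\}$ so small that $d$ is $C^{3,1}$ on a neighborhood of $\{|d|\le t_0\}$. For $z_0\in\partial\Omega$ we set
\begin{equation}\label{Psi}
\Psi(x)=\psi(x)-\frac\theta2|x-z_0|^2 .
\end{equation}
On $\ol\Omega$ we then have $D^2\Psi-\theta I\in\Gamma_k$ and $\Psi\le-c\,(d+|x-z_0|^2)$.

We use the following known result.

\begin{theorem}[\cite{CNS,K1,K2,ITW}]\label{known}
Let $\Omega$ and $\varphi$ be as in Theorem \ref{main}. If $f\in C^\infty(\ol\Omega)$ is positive, then \eqref{DP} has a $k$-convex solution in $C^2(\ol\Omega)$. Its $C^2$ norm is bounded in terms of $n$, $k$, $\Omega$ and upper bounds for $|\varphi|_{C^{3,1}}$ and $|f^{1/k}|_{C^{1,1}}$.
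\end{theorem}

The bound in Theorem \ref{known} will be needed only for constant $f$.

From now on $u$ is as in Theorem \ref{main}. By homogeneity we may assume $|\varphi|_{C^{3,1}}\le1$ and $|f|_{C^{k-2,\gamma}}\le1$. We extend $\varphi$ and $f$ to $\R^n$ with compact support and comparable norms. The extension of $f$ may change sign, and we put $g=|f|^{1/k}$.

Let $u_0$ be the solution of \eqref{DP} with the constant right hand side $\min_{\ol\Omega}f$. Theorem \ref{known} and the comparison principle give
\begin{equation}\label{u0}
|u_0|_{C^2(\ol\Omega)}\le C,\qquad u_0+C\psi\le u\le u_0,\qquad |u-\varphi|\le C|\psi|\quad\text{on }\ol\Omega.
\end{equation}

It is enough to prove $|u|_{C^{1,\alpha}(\ol\Omega)}\le C$ under the additional assumption
\begin{equation}\label{lip}
|Du|\le1\quad\text{on }\ol\Omega.
\end{equation}
Indeed, in general we apply this case to $u/\Lambda$ with $\Lambda=1+\sup|Du|$, and obtain $|u|_{C^{1,\alpha}}\le C\Lambda$. The interpolation inequality $\sup|Du|\le\epsilon|u|_{C^{1,\alpha}}+C_\epsilon\sup|u|$ and \eqref{u0} then give $\Lambda\le C$. We assume \eqref{lip} in Sections 4--6.

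\section{An inequality for $k$-th roots}

For a function $w$ on $\R$, set
\[
\mathcal Iw(t)=\int_0^\infty\frac{w(t+\tau)+w(t-\tau)-2w(t)}{\tau^{1+q}}\,d\tau .
\]
This is a negative multiple of $(-\Delta)^{q/2}w$.

\begin{lemma}\label{contour}
Let $P$ be a polynomial of degree at most $k$ with complex coefficients, and let $w=|P|^{1/k}$ on $\R$. Then $\mathcal Iw(t)\ge0$ whenever $P(t)\ne0$.
\end{lemma}

\begin{proof}
We may assume that the point is $0$ and that $P(t)=\prod_{j=1}^k(1-a_jt)$ with $a_j\in\mathbb C$. Since $|1-a_jt|\ge|1-t\operatorname{Re}a_j|$ for real $t$, we may also assume that the $a_j$ are real.

Let $H(\zeta)=\prod_j(1-a_j\zeta)^{1/k}$ be the branch with $H(0)=1$ which is holomorphic in the upper half plane. It is continuous up to the real axis and holomorphic near $0$. Moreover, $b=H'(0)$ is real and $|H(\zeta)|\le C_P(1+|\zeta|)$. Define $\zeta^{-1-q}$ using $0\le\arg\zeta\le\pi$. Since $1<q<2$, Cauchy's theorem gives
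\begin{equation}\label{cauchy}
\int_\R\big(H(t)-1-bt\big)\,t^{-1-q}\,dt=0.
\end{equation}

Let $N(t)\in\{0,\dots,k\}$ be the number of zeros of $P$ between $0$ and $t$, counted with multiplicity. Away from these zeros,
\[
H(t)=w(t)e^{-i\pi N(t)/k}\quad(t>0),\qquad H(t)=w(t)e^{i\pi N(t)/k}\quad(t<0).
\]
Also $t^{-1-q}=|t|^{-1-q}e^{-i\pi/k}$ for $t<0$. We multiply \eqref{cauchy} by $e^{i\pi/(2k)}$ and take the real part. This gives
\[
\int_\R\Big(w(t)\cos\frac{(2N(t)-1)\pi}{2k}-(1+bt)\cos\frac{\pi}{2k}\Big)|t|^{-1-q}\,dt=0.
\]
For $0\le N\le k$ we have $\cos\frac{(2N-1)\pi}{2k}\le\cos\frac\pi{2k}$, and the latter number is positive. Hence
\[
\mathcal Iw(0)=\int_\R\big(w(t)-1-bt\big)|t|^{-1-q}\,dt\ge0.\qedhere
\]
\end{proof}

Let $\mu$ be the symmetric stable probability density on $\R$ with Fourier transform $e^{-|\xi|^q}$. It is even, smooth and positive, and
\begin{equation}\label{tail}
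\mu(t)\le C(1+|t|)^{-1-q};
\end{equation}
see \cite{BG}. In particular $\int|t|^\beta\mu\,dt<\infty$.

\begin{lemma}\label{mean}
Every polynomial $P$ of degree at most $k$ satisfies
\[
\int_\R|P(t)|^{1/k}\mu(t)\,dt\ge|P(0)|^{1/k}.
\]
\end{lemma}

\begin{proof}
Let $\mu_\tau$ be the probability density with Fourier transform $e^{-\tau|\xi|^q}$. For $w\in C_c^\infty(\R)$ we have
\[
\int_\R w\mu\,dt-w(0)=c_q\int_0^1\!\!\int_\R(\mathcal Iw)\,\mu_\tau\,dt\,d\tau,\qquad c_q>0.
\]
This identity extends to smooth $w$ with $w'$ and $w''$ bounded. To see this, cut off $w$ at scale $R\to\infty$. The second differences with step $\tau$ are $O(\min\{\tau,\tau^2\})$ uniformly in $R$, so dominated convergence applies.

If $P$ has no real zeros, then $w=|P|^{1/k}$ is such a function, and the assertion follows from Lemma \ref{contour}. The general case follows by moving the zeros off the real axis and passing to the limit.
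\end{proof}

Let $de$ be the normalized surface measure on $\mathbb S^{n-1}$. For $h>0$, define
\[
G_h(x)=\int_{\mathbb S^{n-1}}\int_\R g(x+hte)\,\mu(t)\,dt\,de .
\]
The differentiability of $f$ is used only in the next proposition.

\begin{proposition}\label{roots}
For $x\in\ol\Omega$ and $h>0$,
\begin{equation}\label{rootsest}
G_h(x)^{\frac k{k-1}}\ge f(x)^{\frac1{k-1}}-Ch^{\frac s{k-1}}.
\end{equation}
\end{proposition}

\begin{proof}
Fix $e$, and let $P$ be the Taylor polynomial of order $k-2$ at $t=0$ of $f(x+hte)/f(x)$. Then $P(0)=1$ and
\[
\Big|\frac{f(x+hte)}{f(x)}-P(t)\Big|\le\delta|t|^s\quad(t\in\R),\qquad\text{where }\delta=\frac{Ch^s}{f(x)}.
\]
For $\xi\ge0$ we have $(1-\xi)_+^{1/k}\ge1-\xi^{1/(k-1)}$. Taking $\xi=\delta|t|^s/|P(t)|$, we obtain
\begin{equation}\label{taylor}
\frac{g(x+hte)}{g(x)}\ge|P(t)|^{\frac1k}-\delta^{\frac1{k-1}}\,|t|^{\frac s{k-1}}\,|P(t)|^{-\frac1{k(k-1)}}
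\end{equation}
wherever $P(t)\neq0$.

Write $P(t)=\prod_{j=1}^{k-2}(1-a_jt)$. Since $s<k-1$ and $\frac{k-2}{k(k-1)}<\frac12$,
\[
|t|^{\frac s{k-1}}|P(t)|^{-\frac1{k(k-1)}}\le(1+|t|)\Big(1+\sum_j|1-t\operatorname{Re}a_j|^{-1/2}\Big).
\]
We claim that $\int(1+|t|)|1-at|^{-1/2}\mu\,dt\le C$ for all real $a$. The set where $|1-at|\ge\frac12$ contributes at most $C$, by \eqref{tail}. On its complement, $|t|\ge1/(2|a|)$, so that $(1+|t|)\mu(t)\le C|a|$. The integral of $|1-at|^{-1/2}$ over this complement is $C/|a|$, which proves the claim.

We now integrate \eqref{taylor}, use Lemma \ref{mean}, and average over $e$. This gives $G_h(x)\ge g(x)(1-C\delta^{1/(k-1)})$. By Bernoulli's inequality,
\[
G_h(x)^{\frac k{k-1}}\ge f(x)^{\frac1{k-1}}\big(1-2C\delta^{\frac1{k-1}}\big),
\]
which is \eqref{rootsest}.
\end{proof}

\section{The maximum principle for spherical means}

In this section we reduce the global estimate to a statement about the boundary.

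\begin{proposition}\label{reduce}
Let $0<r_0<1$ and $C_0>0$. Suppose that $u$ has a continuous extension $\tilde u$ to $\Omega'=\{d>-2r_0\}$ such that
\begin{enumerate}
\item[(i)] $\tr(LD^2\tilde u)\ge g$ in $\Omega'$ in the sense of distributions, for every $L\in\mathcal A$;
\item[(ii)] $\tilde u(y)\le u(z)+Du(z)\cdot(y-z)+C_0|y-z|^\beta$ for $z\in\partial\Omega$ and $|y-z|<2r_0$.
\end{enumerate}
Then $|u|_{C^{1,\alpha}(\ol\Omega)}\le C$, where $C$ depends also on $r_0$ and $C_0$.
\end{proposition}

\begin{proof}
In this proof, constants may depend on $r_0$ and $C_0$. By (i), $\Delta\tilde u$ is a nonnegative measure. For $x\in\ol\Omega$ and $0<r\le r_0$, put
\begin{equation}\label{green}
m(x,r)=\int_{\mathbb S^{n-1}}\tilde u(x+re)\,de-u(x)
=\frac1{|\mathbb S^{n-1}|}\int_0^r\rho^{1-n}\,\Delta\tilde u(B_\rho(x))\,d\rho .
\end{equation}
This quantity is nonnegative and nondecreasing in $r$. By (ii), \eqref{u0} and \eqref{lip}, it is at most $C$. Set
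\[
A=\sup\{r^{-\beta}m(x,r):\ x\in\ol\Omega,\ 0<r\le r_0\}.
\]
This number is finite. For $r\le d(x)$ this follows from $u\in C^2(\ol\Omega)$. For $r>d(x)$ we use in addition (ii) at a nearest boundary point.

We shall prove that $A\le C$, so we may assume that $A$ is large. Choose $x_1$ and $h$ with $m(x_1,h)\ge\frac12Ah^\beta$. Then $h\le CA^{-1/\beta}$ is small.

\medskip
\textbf{Step 1. The averaged function.}
Let $0\le\chi\le1$ be smooth, with $\chi=1$ on $[0,r_0/2]$ and $\chi=0$ on $[r_0,\infty)$. On $\ol\Omega$ define
\[
v(x)=u(x)+\int_\R m(x,h|t|)\,\chi(h|t|)\,\mu(t)\,dt.
\]
Equivalently, $v=\lambda u+J*\tilde u$, where
\[
J(y)=\frac{2\,\mu(|y|/h)\,\chi(|y|)}{|\mathbb S^{n-1}|\,h\,|y|^{n-1}},\qquad \lambda=1-\int J\ge0.
\]
The kernel $J$ is integrable and is smooth away from $0$, and $u\in C^2(\Omega)$. Hence $v\in C^2(\Omega)\cap C(\ol\Omega)$. By (i), we have $\tr(LD^2v)\ge J*g$ for all $L\in\mathcal A$. The cutoff removes a mass of at most $Ch^q$, by \eqref{tail}. Thus \eqref{linear} gives
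\begin{equation}\label{vsub}
D^2v\in\ol\Gamma_k,\qquad F(D^2v)\ge G_h-Ch^q\quad\text{in }\Omega.
\end{equation}
Since $\beta<q$ and $F(D^2\psi-\theta I)\ge\theta$, we can fix a constant $B\ge1$, independent of $A$ and $h$, such that
\begin{equation}\label{Mdef}
M:=D^2v+Bh^\beta(D^2\psi-\theta I)\in\Gamma_k,\qquad F(M)\ge G_h\quad\text{in }\Omega.
\end{equation}

Let $c_1=\frac14\int_{1<|t|<2}\mu\,dt$. The monotonicity of $m$ gives $(v-u)(x_1)\ge2c_1Ah^\beta$. On $\partial\Omega$, (ii) gives $m(x,r)\le C_0r^\beta$, and so $v-u\le Ch^\beta$. Therefore, if $A$ is large, the function
\[
v-u+Bh^\beta\psi
\]
attains its maximum over $\ol\Omega$ at an interior point $x_0$, and
\begin{equation}\label{atmax}
(v-u)(x_0)\ge c_1Ah^\beta,\qquad D^2u(x_0)\ge M(x_0)+\theta h^\beta I.
\end{equation}

\medskip
\textbf{Step 2. The Laplacian of $v$ is large at $x_0$.}
Fix $R$ such that $\int_{|t|>R}|t|^\beta\mu\,dt\le c_1/2$. Since $h$ is small, we may assume $Rh\le r_0/2$. By the definition of $A$,
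\[
(v-u)(x_0)\le m(x_0,Rh)+\tfrac12c_1Ah^\beta.
\]
Hence $m(x_0,Rh)\ge\frac12c_1Ah^\beta$. On the other hand, \eqref{green} and Fubini's theorem give
\[
m(x_0,Rh)\le Ch\int_{B_{Rh}(x_0)}|y-x_0|^{1-n}\,d(\Delta\tilde u)(y)\le Ch^2\Delta v(x_0),
\]
because $J(y)\ge ch^{-1}|y|^{1-n}$ for $|y|\le Rh$. It follows that
\begin{equation}\label{largetrace}
\tr M(x_0)\ge\Delta v(x_0)\ge cAh^{\beta-2}.
\end{equation}

\medskip
\textbf{Step 3. The bound for $A$.}
We combine \eqref{atmax}, \eqref{gain2}, \eqref{Mdef}, \eqref{largetrace} and Proposition \ref{roots}. At $x_0$ we obtain
\begin{align*}
f^{\frac1{k-1}}
&\ge\sigma_k(M+\theta h^\beta I)^{\frac1{k-1}}
\ge G_h^{\frac k{k-1}}+ch^\beta(Ah^{\beta-2})^{\frac1{k-1}}\\
&\ge f^{\frac1{k-1}}-Ch^{\frac s{k-1}}+cA^{\frac1{k-1}}h^{\frac{k\beta-2}{k-1}}.
\end{align*}
Since $k\beta-2=s$, this proves $A\le C$.

\medskip
\textbf{Step 4. The H\"older estimate.}
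By \eqref{green} we have $\Delta\tilde u(B_r(x))\le Cr^{n-2}m(x,2r)$ for $x\in\ol\Omega$ and $r\le r_0/2$. Therefore, by a covering argument,
\begin{equation}\label{morrey}
\int_{\Omega\cap B_r(x)}\Delta u\le Cr^{n-1+\alpha}\qquad\text{for all }x\in\R^n,\ r>0.
\end{equation}
Let $w$ be the Newtonian potential of $\mathbf 1_\Omega\,\Delta u$. Summing \eqref{morrey} over dyadic annuli shows that $|w|+|Dw|\le C$ on $\ol\Omega$. It also shows that, for $\delta=|x-x'|$,
\begin{align*}
|Dw(x)-Dw(x')|&\le C\int_{\Omega\cap B_{2\delta}(x)}\big(|y-x|^{1-n}+|y-x'|^{1-n}\big)\Delta u\,dy\\
&\quad+C\delta\int_{\Omega\setminus B_{2\delta}(x)}|y-x|^{-n}\Delta u\,dy\le C\delta^\alpha .
\end{align*}
The function $u-w$ is harmonic in $\Omega$, with boundary values $\varphi-w$ bounded in $C^{1,\alpha}$. By \cite[Theorems 8.33 and 8.34]{GT} it is bounded in $C^{1,\alpha}(\ol\Omega)$, and hence so is $u$.
\end{proof}

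\section{Estimates along the boundary}

For $z\in\partial\Omega$ and $0\le t\le t_0$, let
\[
Q(z,t)=\int_0^1Du\big(z+\lambda t\nu(z)\big)\cdot\nu(z)\,d\lambda.
\]
Thus $tQ(z,t)=u(z+t\nu(z))-\varphi(z)$ and $Q(z,0)=u_\nu(z)$. Near the boundary, a tangential distance $\sqrt t$ corresponds to a depth $t$. For this reason the tangential estimate is needed with the exponent $2\alpha$.

\begin{lemma}\label{tangential}
For $z,z_0\in\partial\Omega$ and $0\le t\le t_0$,
\[
|Q(z,t)-Q(z_0,t)|\le C|z-z_0|^{2\alpha}.
\]
\end{lemma}

\begin{proof}
Since $|Q|\le1$, we may assume that $z$ is close to $z_0$. Write $\partial\Omega$ near $z_0$ as a graph over its tangent plane. Let $z(h)$, $0\le h\le h_0$, be the unit speed ray from $z_0$ toward the projection of $z$, lifted to this graph. Here $h_0<1$ depends only on $\Omega$, and $z=z(h)$ for some $h\le|z-z_0|$.

Let $O_h$ be the rotation in the plane of $\nu(z_0)$ and $\nu(z(h))$ which takes the first vector to the second. Set
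\[
R_hx=z(h)+O_h(x-z_0).
\]
Then $R_0$ is the identity, and $z(h)$ and $O_h$ have two bounded continuous derivatives in $h$. Let $\ell_h$ be the first order Taylor polynomial of $\varphi\circ R_h-\varphi$ at $z_0$. Its coefficients are $O(h)$ and also have two bounded continuous derivatives in $h$. Since $D\psi=-\nu$ on $\partial\Omega$, the function $\psi\circ R_h-\psi$ vanishes at $z_0$ together with its gradient. Hence, on $\ol\Omega$,
\begin{equation}\label{motion}
|\psi\circ R_h-\psi|+|\varphi\circ R_h-\varphi-\ell_h|\le Ch|x-z_0|^2.
\end{equation}

With $\Psi$ as in \eqref{Psi}, consider
\[
\Phi(x,h)=u(R_hx)-u(x)-\ell_h(x)+Ah^{2\alpha}\Psi(x)
\]
on the compact set where $x\in\ol\Omega$, $R_hx\in\ol\Omega$ and $0\le h\le h_0$. We claim that $\Phi\le0$ if $A$ is a sufficiently large constant.

By \eqref{u0} and \eqref{motion},
\[
|u(R_hx)-u(x)-\ell_h(x)|\le C|\psi(x)|+Ch|x-z_0|^2.
\]
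The right hand side is always at most $C|\Psi(x)|$. If $x$ or $R_hx$ lies on $\partial\Omega$, it is at most $Ch|\Psi(x)|$, by \eqref{motion} again. Thus, for large $A$, we have $\Phi\le0$ at such points and also when $h=h_0$. Moreover $\Phi=0$ when $h=0$. If the claim fails, $\Phi$ therefore has a maximum at a point with $x\in\Omega$, $R_hx\in\Omega$ and $0<h<h_0$.

At this point put
\[
X=D^2(u\circ R_h)(x),\qquad Y=D^2u(x),\qquad T=\tr Y,\qquad\epsilon=Ah^{2\alpha}.
\]
From $D_x^2\Phi\le0$ we get $Y\ge X+\epsilon D^2\Psi$, and so
\begin{equation}\label{XY}
Y-\theta\epsilon I-X\in\Gamma_k .
\end{equation}
Since $X\in\Gamma_k$, it follows that $|X|+|Y|+\epsilon\le CT$. In particular $|D_x^2\Phi|\le CT$.

We next show that $T$ is large. By \eqref{lip},
\begin{align*}
\Phi_{hh}&=2\alpha(1-2\alpha)\,\epsilon h^{-2}|\Psi|+O(T+1),\\
D_x\Phi_h&=2\alpha\,\epsilon h^{-1}D\Psi+O(T+1),
\end{align*}
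where the implied constants do not depend on $A$. Since $\Phi_{hh}\le0$ and $2\alpha<1$, the first line gives
\[
\epsilon h^{-2}|\Psi|+|\Phi_{hh}|\le C(T+1).
\]
The Hessian of $\Phi$ in $(x,h)$ is negative semidefinite, so its mixed entries are bounded by its diagonal ones. Hence $|D_x\Phi_h|\le C(T+1)$, and the second line gives $\epsilon h^{-1}|D\Psi|\le C(T+1)$. Now $|\Psi|+|D\Psi|\ge c$ on $\ol\Omega$, because $|\Psi|$ is small only near $z_0$ and $|D\Psi(z_0)|=1$. Therefore $\epsilon/h\le C(T+1)$. As $\epsilon/h\ge A$ is large, we conclude that
\[
T\ge c\,\epsilon/h .
\]

By \eqref{XY} we have $Y-\theta\epsilon I\in\Gamma_k$ and $\sigma_k(Y-\theta\epsilon I)\ge\sigma_k(X)$. Applying \eqref{gain1} to this matrix and using $|f|_{C^{0,\gamma}}\le C$, we obtain
\[
Ch^\gamma\ge f(x)-f(R_hx)=\sigma_k(Y)-\sigma_k(X)\ge c\,\epsilon^{k-1}T\ge cA^kh^{2\gamma-1}\ge cA^kh^\gamma .
\]
This is impossible for large $A$, and the claim is proved.

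Finally, take $x=z_0+t\nu(z_0)$ with $t>0$, and choose $h$ with $z(h)=z$. Then $R_hx=z+t\nu(z)$, $\ell_h(x)=\varphi(z)-\varphi(z_0)+O(ht)$ and $|\Psi(x)|\le Ct$. The inequality $\Phi\le0$ gives
\[
Q(z,t)-Q(z_0,t)\le Ch^{2\alpha}\le C|z-z_0|^{2\alpha}.
\]
We interchange $z$ and $z_0$ to get the opposite inequality. The case $t=0$ follows by continuity.
\end{proof}

\section{Estimates across the boundary}

We first bound $u$ from above along the interior normals.

\begin{lemma}\label{normal}
For $z_0\in\partial\Omega$ and $0<t\le t_0$,
\[
u(z_0+t\nu(z_0))\le\varphi(z_0)+t\,u_\nu(z_0)+Ct^{1+\alpha}.
\]
\end{lemma}

\begin{proof}
Let $S=\{0<d<t\}$ and $\tau=t-Kt^2\in[t/2,t]$. In $S$ we have $-\tau<\psi<0$ and $|D\psi|\ge\frac12$. Put
\[
b=\tau^{-1}(u_0-u)(z_0+t\nu(z_0)).
\]
By \eqref{u0}, $0\le b\le C$. The function defined like $Q$, with $u_0$ in place of $u$, is uniformly Lipschitz in $z$. So at a point $x=z+t\nu(z)$ of $\{d=t\}$, Lemma \ref{tangential} and Young's inequality give
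\begin{equation}\label{top}
\begin{aligned}
(u_0-u)(x)&\le b\tau+Ct|z-z_0|^{2\alpha}\\
&\le b\tau+Ct^\alpha\big(t+|z-z_0|^2\big)\le-b\psi(x)-Ct^\alpha\Psi(x).
\end{aligned}
\end{equation}

Consider the barrier
\[
w=u_0+b\psi+At^\alpha\Big(\Psi+\psi+\frac{\psi^2}{2\tau}\Big).
\]
Since $\psi+\psi^2/(2\tau)\le0$ in $\ol S$, \eqref{top} shows that $w\le u$ on $\partial S$ if $A$ is large. Since $b\ge0$ and $1+\psi/\tau\ge0$, we have
\[
D^2w-At^\alpha\big(\theta I+\tau^{-1}D\psi\otimes D\psi\big)\in\Gamma_k\quad\text{in }S.
\]
By \eqref{rank1}, $\sigma_k(D^2w)\ge cA^kt^{\gamma-1}$, which exceeds $f$ if $A$ is large. Hence $w\le u$ in $S$. Equality holds at $z_0$, and so
\[
u_\nu(z_0)\ge(u_0)_\nu(z_0)-b-2At^\alpha.
\]
On the other hand, the definition of $b$ and \eqref{u0} give
\[
u(z_0+t\nu(z_0))\le\varphi(z_0)+t\big((u_0)_\nu(z_0)-b\big)+Ct^2.
\]
The lemma follows from these two inequalities.
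\end{proof}

\begin{lemma}\label{extension}
There are $r_0$ and $C_0$, depending only on $n,k,\gamma,\Omega$, for which $u$ has an extension with properties {\rm(i)} and {\rm(ii)} of Proposition \ref{reduce}.
\end{lemma}

\begin{proof}
Put $\omega=\varphi_\nu-u_\nu$ on $\partial\Omega$. By \eqref{lip} and Lemma \ref{tangential}, $|\omega|_{C^{0,2\alpha}(\partial\Omega)}\le C$. For $z\in\partial\Omega$, the function
\[
w_z=\varphi+\omega(z)\psi
\]
agrees with $u$ on $\partial\Omega$ and has the same gradient as $u$ at $z$. Consequently $D^2w_z(z)$ and $D^2u(z)$ have the same restriction to $\nu(z)^\perp$, and this restriction lies in $\Gamma_{k-1}$.

Let $A$ be large and then $r_0<t_0/2$ small; both will be fixed below. For $-2r_0<d(x)\le0$, define
\[
\tilde u(x)=\max_{z\in\partial\Omega}W_z(x),\qquad
W_z(x)=w_z(x)-|x-z|^{2+2\alpha}+A\psi(x)^{1+\alpha}.
\]
On $\partial\Omega$ this maximum equals $\varphi$, so $\tilde u$ is a continuous extension of $u$.

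Fix $x\in\Omega'\setminus\ol\Omega$. Let $\bar x$ be the nearest boundary point, and let $z$ attain the maximum. We abbreviate $\psi=\psi(x)$, and note that $|x-\bar x|\le\psi$ and $|z-\bar x|\le2|x-z|$. From $W_z(x)\ge W_{\bar x}(x)$ we get
\[
|x-z|^{2+2\alpha}\le|x-\bar x|^{2+2\alpha}+C\psi|z-\bar x|^{2\alpha}\le C\psi|x-z|^{2\alpha}.
\]
Hence
\begin{equation}\label{near}
|x-z|\le C\psi^{1/2},
\end{equation}
with $C$ independent of $A$.

\medskip
\emph{Proof of} (i). Let $e=D\psi(x)/|D\psi(x)|=-\nu(\bar x)$. By \eqref{near}, $|e+\nu(z)|\le C\psi^{1/2}$. Conjugating $D^2w_z(z)$ by a rotation of this size, we obtain a matrix $H$ such that
\[
|H|\le C,\qquad H|_{e^\perp}\in\Gamma_{k-1},\qquad|D^2w_z(x)-H|\le C\psi^{1/2}\le C\psi^\alpha.
\]
By \eqref{near}, the Hessian of $|\cdot-z|^{2+2\alpha}$ at $x$ is also $O(\psi^\alpha)$. Moreover,
\[
D^2(\psi^{1+\alpha})=(1+\alpha)\big(\psi^\alpha D^2\psi+\alpha\psi^{\alpha-1}|D\psi|^2\,e\otimes e\big),\qquad|D\psi(x)|\ge1.
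\]
In view of \eqref{psi}, we can fix $A\ge1$ so large that
\[
D^2W_z(x)-(H+\eta I+\Lambda\,e\otimes e)\in\Gamma_k,
\qquad\text{where }\eta=A\theta\psi^\alpha,\ \Lambda=A\alpha\psi^{\alpha-1}.
\]
If $r_0$ is small, then $\eta\le1$, and \eqref{rank1} gives, for $1\le j\le k$,
\[
\sigma_j(H+\eta I+\Lambda\,e\otimes e)\ge-C+\Lambda\eta^{j-1}\ge-C+c\,\psi^{\gamma-1}.
\]
Since $\gamma<1$, we can fix $r_0$ so that the right hand side exceeds $\sup_{\R^n}|f|$. Then $D^2W_z(x)\in\Gamma_k$ and $F(D^2W_z(x))\ge g(x)$.

The function $W_z$ touches $\tilde u$ from below at $x$. By \eqref{linear}, the inequality $\tr(LD^2\tilde u)\ge g$ therefore holds at $x$ in the viscosity sense, for every $L\in\mathcal A$. In $\Omega$ it holds classically. At a point $z\in\partial\Omega$, we use $u\in C^2(\ol\Omega)$ on one side and $\tilde u\ge W_z$ on the other to get
\[
\tilde u(z+t\nu)+\tilde u(z-t\nu)-2\tilde u(z)\ge\tfrac12t^{1+\alpha}
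\]
for all sufficiently small $t>0$. So no $C^2$ function touches $\tilde u$ from above at $z$, and the viscosity inequality holds throughout $\Omega'$. For a linear elliptic operator with constant coefficients and a continuous right hand side, continuous viscosity subsolutions are distributional subsolutions \cite{Ishii}. This proves (i).

\medskip
\emph{Proof of} (ii). For $|d(x)|<2r_0$ we have
\begin{equation}\label{twosided}
\tilde u(x)\le w_{\bar x}(x)+C|d(x)|^{1+\alpha}.
\end{equation}
Inside $\Omega$ this is Lemma \ref{normal}. Outside $\Omega$ it follows from \eqref{near}, which gives $|\omega(z)-\omega(\bar x)|\le C\psi^\alpha$ for the maximizing point $z$.

Now let $z\in\partial\Omega$ be arbitrary and $|x-z|<2r_0$. Then $|d(x)|\le|x-z|$ and $|\bar x-z|\le2|x-z|$, so that
\[
|w_{\bar x}(x)-w_z(x)|\le C|x-z|^{1+2\alpha}.
\]
Property (ii) follows from \eqref{twosided} and the Taylor expansion of $w_z$ at $z$.
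\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Lemma \ref{extension} and Proposition \ref{reduce} give $|u|_{C^{1,\alpha}(\ol\Omega)}\le C$ under the normalizations of Section 2. As explained there, this implies \eqref{est}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{exist}]
Mollify an extension of $f$ and add small positive constants. This gives smooth functions $f_j$, positive on $\ol\Omega$, with $f_j\to f$ uniformly and
\[
\limsup_j|f_j|_{C^{k-2,\gamma}(\ol\Omega)}\le C|f|_{C^{k-2,\gamma}(\ol\Omega)}.
\]
Let $u_j\in C^2(\ol\Omega)$ be the corresponding solutions given by Theorem \ref{known}. By Theorem \ref{main}, a subsequence converges in $C^1(\ol\Omega)$ to a viscosity solution which satisfies \eqref{est}.

To prove uniqueness, let $w$ be any solution, and let $\epsilon_j=\sup_\Omega|f_j^{1/k}-f^{1/k}|+1/j$. Using $u_j\pm C\epsilon_j\psi$ as test functions, together with the superadditivity of $F$, we find $|w-u_j|\le C\epsilon_j|\psi|$. Hence $w=\lim u_j$.
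\end{proof}

\section{Examples}

\begin{proof}[Proof of Theorem \ref{sharp}]
Let $l\ge0$ be an integer, and let $b\ge1$ satisfy $kb-2>l+\gamma$. Choose an integer $m\ge2$ such that
\[
kb-2-\frac{k-1}m\ge l+\gamma.
\]
Writing $x=(x',x_n)$, set
\[
\varrho(x)=\big(|x'|^{4m}+x_n^2\big)^{1/2},\qquad u=\varrho^b.
\]
The function $\varrho$ is convex and is Lipschitz on $\ol B_1$. The function $u$ is convex and is smooth away from the origin. In particular $\varphi=u|_{\partial B_1}$ is smooth. Put $f=\sigma_k(D^2u)\ge0$ away from the origin, and $f(0)=0$.

Under the dilations $(x',x_n)\mapsto(\lambda^{1/(2m)}x',\lambda x_n)$, the function $u$ is homogeneous of degree $b$. Each principal minor of order $k$ of $D^2u$ is therefore homogeneous, of degree at least $kb-2-(k-1)/m$. Each differentiation lowers the degree by at most one. It follows that
\[
|D^jf|\le C\varrho^{\,l+\gamma-j}\quad\text{on }\ol B_1\setminus\{0\},\qquad0\le j\le l+1,
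\]
where $C$ now depends on $n,k,l,b,m$. Thus $f\in C^l(\ol B_1)$. If $|x-y|\le c\varrho(x)$, the bound for $D^{l+1}f$ gives $|D^lf(x)-D^lf(y)|\le C|x-y|^\gamma$. Otherwise $\varrho(x)+\varrho(y)\le C|x-y|$, and the bound for $D^lf$ gives the same inequality. Hence $f\in C^{l,\gamma}(\ol B_1)$.

The equation also holds at the origin in the viscosity sense. The subsolution condition holds because $u$ is convex and $f(0)=0$. Suppose $\phi$ touches $u$ from below at $0$. Since $u(x',0)=|x'|^{2mb}=o(|x'|^2)$, we have $D^2\phi(0)|_{e_n^\perp}\le0$. So $D^2\phi(0)\notin\Gamma_k$, and the supersolution condition holds as well. Thus $u$ is the solution of \eqref{DP} in $B_1$, and
\[
u(0,x_n)=|x_n|^b.
\]
Part (1) follows by taking $l=k-2$ and $1+\gamma/k<b<\min\{1+\alpha',2\}$. Part (2) follows by taking $l=k-3$ and $b=1$.
\end{proof}

\end{document}
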